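\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}
\newcommand{\T}{\mathbb T}
\newcommand{\R}{\mathbb R}
\newcommand{\PP}{\mathbb P}
\newcommand{\cE}{\mathcal E}
\newcommand{\cK}{\mathcal K}
\newcommand{\sD}{\mathsf D}
\newcommand{\one}{\mathbf 1}
\newcommand{\e}{\varepsilon}

\title{Derivation of the Vlasov--Darwin system\\ from point charges in two dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study $N$ relativistic point charges on the two dimensional torus,
coupled through their electric and magnetic fields by the Darwin
Lagrangian in the mean field scaling. The interaction is not regularized
and there is no noise. For independent initial data we prove that, with
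probability tending to one, the motion exists on any given time interval
and every particle stays within $N^{-1/2+\e}$ of a characteristic of the
relativistic Vlasov--Darwin system. Marginals of up to $N^{1-\e}$
particles factorize in total variation. The proof combines an a priori
bound on the $N$-body density, which limits close encounters, with a
stability estimate for the trajectories, which in turn recovers this bound.
\end{abstract}

\section{Introduction}

A plasma consists of point charges, but kinetic theory describes it by a
smooth density moving in its own electromagnetic field. To justify this
description one starts from $N$ charges with a coupling of order $1/N$ and
lets $N\to\infty$. If only the electric field is kept, the microscopic
model is Newton's equation with the Coulomb force. If the magnetic field is
to be kept as well, the Maxwell--Lorentz equations cannot be used as they
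stand, since the self-force of a point charge is undefined. The standard
substitute is the Lagrangian of Darwin \cite{Da}. It contains the Coulomb,
magnetic and inductive forces and omits radiation. Kunze and Spohn
\cite{KS} derived it for slowly moving charges in three dimensions.

The corresponding kinetic equation is the Vlasov--Darwin system. It is
obtained from the Vlasov--Maxwell system by dropping the transverse
displacement current, and it has long been used to simulate low frequency
electromagnetic plasmas \cite{NL}. See \cite{BK} for its relation to the
Vlasov--Maxwell system and \cite{Pa,SAI} for its Cauchy problem. We derive
it here from the Darwin dynamics of point charges in two dimensions, for
arbitrary coupling strength and on arbitrary time intervals.

For Lipschitz pair forces the mean field limit is due to Braun and Hepp
\cite{BH} and Dobrushin \cite{Do}. Hauray and Jabin \cite{HJ} treated
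forces of size $|x|^{-s}$ with $s<1$, and Jabin and Wang \cite{JW} treated
bounded forces. The Coulomb force was first reached with an $N$ dependent
cutoff. Lazarovici and Pickl \cite{LP} allowed the radius $N^{-1/3+\e}$ in
three dimensions, and Feistl-Held and Pickl \cite{FP} reached $N^{-2}$ in
two. The cutoff has been removed only recently. Duerinckx and Jabin
\cite{DJ} derived the two dimensional Vlasov--Poisson equation by a duality
method. He and Lin \cite{HL1,HL2} derived the three dimensional equation on
a short time interval. These results are electrostatic.

Much less is known when the particles generate a magnetic field. Golse
\cite{Go} derived a regularized Vlasov--Maxwell system from charges of
fixed size. Lazarovici \cite{La} obtained the Vlasov--Maxwell system itself
from charges of radius $N^{-s}$, $s<1/12$. To our knowledge, the literature
contains no derivation from deterministic point charges of a Vlasov
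equation with a self-consistent magnetic field in two or more space
dimensions.

The Darwin dynamics differs from the electrostatic one in two ways. First,
the velocities are found from the momenta by solving $N$ coupled equations.
The Hamiltonian is therefore not a sum of pair terms, and the marginals do
not satisfy the usual BBGKY hierarchy. Second, the mass matrix can
degenerate when two particles come within a distance of order $e^{-cN}$.
Even the existence of the motion is thus a statement about close
encounters.

We compare the particles with independent characteristics, as in
\cite{LP}. Such a comparison locates a particle only up to $N^{-1/2}$, so
it gives no information on closer encounters. For these we use Liouville's
theorem. Suppose that the $N$-body density is at most $\exp(N^a)$ times a
product density, with $a$ small. Then concentration inequalities for
independent particles can be applied to the true system at every time. They
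bound the time spent in close encounters, and they exclude distances below
$\exp(-N^{2a})$. This is enough to close the comparison, except for a few
pairs that are close in both position and velocity. We control those by a
virial inequality.

It remains to recover the bound on the density. A direct use of the
trajectory estimate gives only $\exp(N^{1/2+\e})$, which is too weak.
However, the Hamiltonian structure makes the time derivative of the
logarithm of the relative density quadratic in the fluctuations. We bound
its long range part by the trajectory estimate and its short range part by
the density bound itself. The short range yields a small factor, and the
argument closes.

Several tools are taken from earlier work. The different weights for
positions and momenta come from \cite{LP}, the averaging of forces over
short time intervals from \cite{HJ}, and the separate treatment of a few
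exceptional particles from \cite{Gr,FP}. The density bound is a pathwise
form of the relative entropy method \cite{Y,JW}, and the cancellation
\eqref{cancel} is the Hamiltonian version of the one in \cite{JW}.

\section{Many-body Darwin dynamics with mean field coupling}

Let $\T=\R^2/\mathbb Z^2$, and let $|x|$ be the distance from $x\in\T$ to
the origin. The mass and the speed of light are one. Fix $\lambda>0$ and
define
\[
G(x)=\lambda\sum_k\frac{e^{ik\cdot x}}{|k|^2},\qquad
D(x)=\lambda\sum_k\frac{e^{ik\cdot x}}{|k|^2}
\Big(I-\frac{k\otimes k}{|k|^2}\Big),
\]
where $k\in2\pi\mathbb Z^2\setminus\{0\}$. Both kernels are even, smooth
away from the origin, and have nonnegative Fourier coefficients. Near the
origin they differ by smooth functions from
\[
-\frac{\lambda}{2\pi}\log|x|\qquad\text{and}\qquad
\frac{\lambda}{4\pi}\Big(-\log|x|\,I+\frac{x\otimes x}{|x|^2}\Big).
\]
The Darwin pair potential is $\Phi(x;v,v')=G(x)-v\cdot D(x)v'$, and
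$\nabla\Phi$ denotes its gradient in the first argument. For
$|v|,|v'|\le1$ and small $|x|$,
\begin{equation}\label{repulsive}
-x\cdot\nabla\Phi(x;v,v')=\frac{\lambda}{2\pi}
\Big(1-\frac{v\cdot v'}2\Big)+O(|x|)\ge\frac{\lambda}{8\pi}.
\end{equation}
The Lagrangian of the $N$ charges is
\[
\mathcal L_N=-\sum_i\sqrt{1-|v_i|^2}
-\frac1N\sum_{i<j}\Phi(x_i-x_j;v_i,v_j).
\]
Put $\hat v(p)=p/\sqrt{1+|p|^2}$. In terms of the canonical momenta $p_i$,
the equations of motion are
\begin{equation}\label{motion}
\begin{gathered}
\dot x_i=v_i,\qquad
\dot p_i=-\frac1N\sum_{j\ne i}\nabla\Phi(x_i-x_j;v_i,v_j),\\
v_i=\hat v(p_i-A_i),\qquad A_i=\frac1N\sum_{j\ne i}D(x_i-x_j)v_j .
\end{gathered}
\end{equation}
We write $z_i=(x_i,p_i)$, $Z=(z_1,\dots,z_N)$, $r_{ij}=|x_i-x_j|$, and
$|z|=|x|+|p|$.

Let $\sD$ be the symmetric matrix with blocks $N^{-1}D(x_i-x_j)$ for
$i\ne j$ and zero diagonal blocks. Let $\Omega$ be the open set of
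configurations with distinct positions and $I+\sD>0$. On $\Omega$ the
Hessian of $\mathcal L_N$ in the velocities is at least $I+\sD$, and its
gradient diverges as $|v_i|\to1$. The Legendre transform is therefore a
diffeomorphism. Thus \eqref{motion} defines a smooth local Hamiltonian flow
on $\Omega$, which preserves Lebesgue measure. By a solution we always mean
a solution in $\Omega$.

In canonical variables (compare \cite{SAI}) the relativistic
Vlasov--Darwin system reads
\begin{equation}\label{VD}
\begin{gathered}
\partial_tf+V\cdot\nabla_xf+F\cdot\nabla_pf=0,\qquad
V=\hat v(p-A),\qquad F=-\nabla\phi+\nabla A\cdot V,\\
\phi=G*\int f\,dp,\qquad A=D*\int Vf\,dp .
\end{gathered}
\end{equation}
Here $\nabla A\cdot V$ has components $\partial_lA\cdot V$. In the variable
$p-A$ this is the Vlasov equation with the Lorentz force of the fields
$E=-\nabla\phi-\partial_tA$ and $B=\operatorname{curl}A$. As usual on the
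torus, the mean charge and the mean current are compensated by a uniform
background.

We take a probability density $f_0\in C_c^\infty(\T\times\R^2)$ such that,
for every $n\ge1$ and $0<\gamma<1$,
\begin{equation}\label{flat}
|\nabla^nf_0|\le C_{n,\gamma}\,f_0^{1-\gamma}.
\end{equation}
An example is any smooth positive multiple of
$\exp[-1/(P^2-|p|^2)]\one(|p|<P)$ with unit mass. We show in the Appendix
that \eqref{VD} has a unique global smooth solution $f_t$. Let
$\varphi_{t,s}$ be the flow of the vector field $\Xi=(V,F)$. It preserves
volume, and its derivatives are bounded on bounded time intervals.

Let $\bar z_1(0),\dots,\bar z_N(0)$ be independent with density $f_0$, and
put $\bar z_i(t)=(\bar x_i,\bar p_i)(t)=\varphi_{t,0}\bar z_i(0)$. The
particles start at $z_i(0)=\bar z_i(0)$. Our result is the following.

\begin{theorem}\label{main}
Let $\lambda,T,\e>0$ and let $f_0$ satisfy \eqref{flat}. There are
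constants $c,C>0$ and, for all large $N$, a permutation invariant event
$\mathcal G_N$ of probability at least $1-CN^{-c}$ with the following
properties.

(i) On $\mathcal G_N$ the solution of \eqref{motion} exists on $[0,T]$, and
$r_{ij}(t)\ge\exp(-N^\e)$ for $i\ne j$ and $t\le T$.

(ii) On $\mathcal G_N$,
\[
\max_i\sup_{t\le T}\Big(|z_i(t)-\bar z_i(t)|
+|v_i(t)-V(t,\bar z_i(t))|\Big)\le N^{-1/2+\e}.
\]

(iii) Let $f^{(k)}_{N,t}$ be the density of $(z_1(t),\dots,z_k(t))$
conditioned on $\mathcal G_N$. For $1\le k\le N$,
\[
\sup_{t\le T}\big\|f^{(k)}_{N,t}-f_t^{\otimes k}\big\|_{L^1}
\le C\sqrt{k\,N^{-1+\e}} .
\]
\end{theorem}

\noindent{\it Remark 1:} The theorem also holds if the positions and
\emph{velocities} are independent, that is, if $x_i(0)=\bar x_i(0)$ and
$v_i(0)=V(0,\bar z_i(0))$. We prove this at the end of
Section~\ref{sec:remove}.

\medskip
\noindent{\it Remark 2:} The proof uses that both positions and velocities
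are two dimensional. It also uses Liouville's theorem for the particles
alone, so it does not cover retarded interactions.

\medskip
\noindent{\it Convention:} Constants $c,C$ may depend on
$\lambda,T,\e,f_0$, and $N$ is large. We write $X\prec Y$ if
$|X|\le C_\gamma N^\gamma Y$ for every $\gamma>0$, with deterministic
constants. Time arguments are often omitted.

\section{Independent characteristics}

Fix $a=\min(\e/5,10^{-3})$ and set
\begin{gather*}
W_*=N^a,\qquad L=N^{2a},\qquad R=N^{-1/2},\qquad
d_0=N^{-1/2+3a},\qquad \delta_*=N^{-1/2+4a},\qquad d_1=N^{-0.35},\\
\omega=(\log N)^{1/2},\qquad\Lambda=(\log N)^{2/3},\qquad
\delta(t)=N^{-1/2}(\log N)^2e^{\Lambda t}.
\end{gather*}
Note that $\omega\delta(T)\prec N^{-1/2}$. Suppose that $|p|\le P$ on the
support of $f_0$. Put $\cK_t=\varphi_{t,0}\{|p|\le P+1\}$, and choose $P_1$
such that $|p|\le P_1$ on $\cK_t$ for $t\le T+1$.

We begin with the time that two characteristics can spend near each other.

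\begin{lemma}\label{passage}
Let $z,z'\in\cK_s$ and $d=|z-z'|>0$. Let $\xi(t),\xi'(t)$ be the positions
of $\varphi_{t,s}z$ and $\varphi_{t,s}z'$. Let $y$ be a $C^1$ curve in
$\T$, defined on an interval in $[0,T+1]$, with
\[
|y-(\xi-\xi')|+|\dot y-(\dot\xi-\dot\xi')|\le cd .
\]
If $c$ is small enough, then $|\{t:|y(t)|\le r\}|\le Cr/d$ for all $r>0$.
\end{lemma}

\begin{proof}
The flow and the map $(x,p)\mapsto(x,V)$ are bi-Lipschitz on bounded sets.
Hence $|\xi-\xi'|+|\dot\xi-\dot\xi'|\ge10cd$ if $c$ is small. Also,
$\dot\xi-\dot\xi'$ is Lipschitz in time with constant $Cd$. We may assume
$r\le cd$. Divide the time interval into boundedly many pieces of small
fixed length. If $|y|\le r$ at some time in a piece, then
$|\dot\xi-\dot\xi'|\ge8cd$ at that time. Throughout that piece $y$ stays in
a coordinate disc, and its velocity in one fixed direction is at least
$5cd$. This gives the claim.
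\end{proof}

Next we state the concentration inequality that we use for sums over pairs.

\begin{lemma}\label{ustat}
Let $X_1,\dots,X_N$ be independent with law $\nu$, and let $|h|\le m_\infty$.
Suppose that, whichever variable of $h$ is integrated and for every value
of the other,
\[
\Big|\int h\,d\nu\Big|\le m_0,\qquad\int|h|\,d\nu\le m_1,\qquad
\int h^2d\nu\le m_2^2 .
\]
For $1\le y\le\sqrt N$, with probability at least $1-Ce^{-y}$,
\[
\Big|\frac1N\sum_{i\ne j}h(X_i,X_j)\Big|
\le C\Big(Nm_0+m_2\sqrt y+m_1y+\frac{m_\infty y^2}N\Big).
\]
In particular the left side is at most $C(Nm_1+m_\infty y^2/N)$ with this
probability.
\end{lemma}

\begin{proof}
We use the inequality of Gin\'e, Lata{\l}a and Zinn \cite{GLZ} (see also
\cite[Section 3.4]{GN}). If $q$ is bounded and symmetric and
$\int q(\cdot,x)\,d\nu=0$ for all $x$, then, with probability at least
$1-Ce^{-y}$ and with a universal $C$,
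\[
\Big|\sum_{i\ne j}q(X_i,X_j)\Big|\le C\Big(N\|q\|_{2}\,y^{1/2}
+N\|q\|_{L^2\to L^2}\,y+\sqrt N\sup_x\|q(\cdot,x)\|_2\,y^{3/2}
+\|q\|_\infty y^2\Big).
\]
We may assume $m_0\le\min(m_1,m_2,m_\infty)$. Symmetrize $h$ and center it
in each variable. The centering changes it by at most $3m_0$, and the
operator norm of the result is at most $4m_1$ by Schur's test. This proves
the first bound. For the second, take $m_0=m_1$ and $m_2^2=m_1m_\infty$.
\end{proof}

We now introduce the kernels whose empirical sums will be needed. Let
\[
\theta_t=\log(f_t+N^{-1}).
\]
This function is transported by $\Xi$, and its gradient is supported in the
support of $f_t$. Condition \eqref{flat} is preserved by the flow, so
$\nabla^n\theta\prec1$ for $n\ge1$. Write
$\{\theta,\sigma\}=\nabla_x\theta\cdot\nabla_p\sigma
-\nabla_p\theta\cdot\nabla_x\sigma$. Both $\nabla\theta$ and
$f\nabla\theta$ are gradients of smooth compactly supported functions.
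Therefore
\begin{equation}\label{cancel}
\int\{\theta,\sigma\}\,dz=\int\{\theta,\sigma\}f\,dz=0
\qquad\text{for all }\sigma\in W^{1,1}_{\rm loc}.
\end{equation}
Define
\begin{align*}
k_0(z,z')&=D(x-x')V(z'),&
k_1(z,z')&=-\nabla\Phi(x-x';V(z),V(z')),\\
k_2(z,z')&=\nabla D(x-x')V(z'),&
k_3(z,z')&=-\{\theta,D(\cdot-x)V\}(z').
\end{align*}
Their integrals against $f(z')\,dz'$ are $A$, $F$, $\nabla A$ and $0$. Each
of them satisfies
\begin{equation}\label{kernel}
|k|+|\nabla_{p,p'}k|\le\frac M{|x-x'|},\qquad
|\nabla_{x,x'}k|+|\partial_tk|\le\frac M{|x-x'|^2},
\end{equation}
with $M=C$ for $k_0,k_1,k_2$ and $M\prec1$ for $k_3$. Fix a smooth
$0\le\chi\le1$ which vanishes on $[0,1/2]$ and equals one on $[1,\infty)$.
Put $\chi_r=\chi(|x-x'|/r)$ and $k^R=\chi_Rk$.

Finally we classify the pairs by $d_{ij}=|\bar z_i(0)-\bar z_j(0)|$. A pair
is \emph{slow} if $d_{ij}\le d_1\log N$ and \emph{fast} otherwise. A slow
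pair is \emph{tight} if $d_{ij}\le d_0$. A particle is \emph{ordinary} if
it belongs to no tight pair.

\begin{lemma}\label{typical}
The event $\cE$ on which the following statements hold has probability at
least $1-CN^{-a/4}$.

(i) For all $t\le T$, $x\in\T$ and $r>0$, we have
$\#\{j:|x-\bar x_j(t)|\le r\}\le C(Nr^2+\log N)$.

(ii) For $k\in\{k_0,\dots,k_3\}$, $t\le T$ and $|p|\le P_1$,
\[
\Big|\frac1N\sum_jk^R(z,\bar z_j(t))-\int k^R(z,z')f_t(z')\,dz'\Big|
\le M\delta(0).
\]

(iii) The initial positions are at least $N^{-2}$ apart. There are at most
$N^{13a}$ tight pairs. A member of a tight pair belongs to no other slow
pair, and no particle belongs to more than two slow pairs. Moreover
$N^{-1}\sum_{\rm slow}d_{ij}^{-1}\le N^{-0.04}$.

(iv) With $\bar\mu_t=N^{-1}\sum_j\delta_{\bar z_j(t)}$, we have
$\int_0^T\|\bar\mu_t-f_t\|_{H^{-4}}^2dt\le N^{-1+a/4}$.
\end{lemma}

\begin{proof}
At each time the $\bar z_j$ are independent, with a bounded and compactly
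supported density. Statement (i) follows from Chernoff's bound on a grid of
mesh $N^{-1}$ in $(t,x)$, for dyadic $r\ge R$.

In (ii) the summands are bounded by $2M\sqrt N$ and have variance at most
$CM^2\log N$. By Bernstein's inequality a deviation $M\delta(0)/2$ has
probability at most $Ce^{-c(\log N)^2}$ at each $(t,z)$. By \eqref{kernel}
a grid with polynomially many points suffices.

For (iii), the conditional probability of $d_{ij}\le d$ given $\bar z_i(0)$
is at most $Cd^4$. The expected number of pairs of positions closer than
$N^{-2}$ is $O(N^{-2})$, and that of tight pairs is $O(N^{12a})$. The two
excluded configurations have expected numbers
$\prec N^3d_0^4d_1^4=N^{-0.4+12a}$ and $\prec N^4d_1^{12}=N^{-0.2}$. The
last sum has expectation $\prec Nd_1^3=N^{-0.05}$.

In (iv) the expectation is $O(N^{-1})$, since point masses are bounded in
$H^{-4}$. Markov's inequality gives (iii) and (iv).
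\end{proof}

\section{Structure of the proof}

Here we reduce Theorem \ref{main} to four estimates, which are established
in Sections \ref{sec:apriori}--\ref{sec:remove}. From now on we work on
$\cE$.

\subsection{The stopped dynamics}

The logarithm of the relative $N$-body density is measured by
\[
W(t)=\sum_i\big[\theta_0(\bar z_i(0))-\theta_t(z_i(t))\big].
\]
Let $T_*$ be the supremum of the times in $[0,T]$ up to which the solution
exists and satisfies
\begin{gather}
|x_i-\bar x_i|\le\delta(t),\quad|p_i-\bar p_i|\le\omega\delta(t)
\quad\text{for ordinary }i,\qquad
|z_i-\bar z_i|\le\delta_*\quad\text{for all other }i,\label{S1}\\
W(t)\le W_*,\label{S2}\\
r_{ij}\ge e^{-L}\quad\text{for }i\ne j.\label{S3}
\end{gather}
The first proposition controls the implicit equation for the velocities.
Put
\[
\alpha_i=A_i-A(t,x_i),\qquad u_i=v_i-V(t,z_i).
\]

\begin{proposition}[Velocities]\label{velocities}
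The initial configuration lies in $\Omega$, and the solution extends beyond
$T_*$. On $[0,T_*]$ we have $\sD\ge-1/2$ and
$|\alpha_i|+|u_i|\le C\omega\delta(t)$ for all $i$.
\end{proposition}

Let $g_t=f_t+N^{-1}\one_{\cK_t}$ and $\nu_t=g_t/\int g_t$. The density
$\nu_t$ is transported by $\varphi$, and $\int g_t=1+O(N^{-1})$. For
$t\le T_*$ we have $z_i(t)\in\cK_t$ by \eqref{S1}. Hence \eqref{S2} gives
$f_0^{\otimes N}(Z(0))\le e^{W_*}g_t^{\otimes N}(Z(t))$. The $N$-body flow
is injective and preserves volume. For each fixed $t$ and each Borel set
$\mathcal B$ it follows that
\begin{equation}\label{transfer}
\PP\big(\cE,\ t\le T_*,\ Z(t)\in\mathcal B\big)
\le Ce^{W_*}\nu_t^{\otimes N}(\mathcal B).
\end{equation}
We shall apply this to polynomially many sets of
$\nu_t^{\otimes N}$-measure $O(e^{-2W_*})$. We say that a statement holds
\emph{with high probability} if the part of $\cE$ where it fails has
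probability $O(e^{-W_*/2})$.

We use two time steps, $\tau_1=N^{-0.1}$ and $\tau_2=N^{-0.6}$. A
\emph{$\tau$-window} is an interval $[n\tau,(n+1)\tau]$ with $n\ge0$ an
integer and $n\tau\le T$. For an interval $J$ define the occupation time
\[
O_{ij}(r,J)=\big|\{t\in J\cap[0,T_*]:r_{ij}(t)\le r\}\big| .
\]

\begin{proposition}[Close encounters]\label{occupation}
Every pair that is not tight satisfies
\begin{equation}\label{onepair}
\int_0^{T_*}\frac{dt}{r_{ij}}\le\frac{CL}{d_{ij}} .
\end{equation}
With high probability, for all $r>0$, all $i$ and all $\tau_1$-windows $J$,
\begin{align}
\frac1N\sum_{j:\,(i,j)\ {\rm fast}}O_{ij}(r,J)
&\le C\tau_1r\,(r+N^{-0.54}),\label{occ1}\\
\frac1{N^2}\sum_{(i,j)\ {\rm fast}}O_{ij}(r,[0,T])
&\le Cr\,(N^{0.06}r+N^{-1.04}).\label{occ2}
\end{align}
\end{proposition}

\subsection{Improvement of the stopping conditions}

\begin{proposition}[Stability]\label{stability}
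With high probability the inequalities \eqref{S1} and \eqref{S2} are strict
on $[0,T_*]$.
\end{proposition}

\begin{lemma}[Absence of collisions]\label{collision}
With high probability \eqref{S3} is strict at time $T_*$.
\end{lemma}

\begin{proof}[Proof of Theorem \ref{main}]
If all three conditions are strict at $T_*$, then $T_*=T$ by continuity and
Proposition \ref{velocities}. Thus $\mathcal G_N=\cE\cap\{T_*=T\}$ has
probability at least $1-CN^{-a/4}$. It is invariant under permutations.
Parts (i) and (ii) follow from \eqref{S3}, \eqref{S1} and Proposition
\ref{velocities}.

By \eqref{transfer}, the relative entropy of $f^{(N)}_{N,t}$ with respect
to $\nu_t^{\otimes N}$ is at most $W_*+C$. Relative entropy with respect to
a product is superadditive over blocks of variables. The entropy of
$f^{(k)}_{N,t}$ relative to $\nu_t^{\otimes k}$ is therefore at most
$(W_*+C)/\lfloor N/k\rfloor$. Part (iii) follows from Pinsker's inequality
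and $\|\nu_t^{\otimes k}-f_t^{\otimes k}\|_{L^1}\le Ck/N$.
\end{proof}

\section{A priori bounds}\label{sec:apriori}

We first record some consequences of \eqref{S1} and \eqref{S3}. Lemma
\ref{typical} (i) gives
\begin{equation}\label{count}
\#\{j:|x-x_j|\le r\}\le CN(r+\delta_*)^2 .
\end{equation}
Put $\bar r_{ij}=|x_i-\bar x_j|$. Summing over dyadic shells, with
\eqref{count} for $r_{ij}$ and Lemma \ref{typical} (i) for $\bar r_{ij}$,
we find
\begin{equation}\label{sums}
\begin{gathered}
\frac1N\sum_{j\ne i}\Big[\log^2\frac2{r_{ij}}+(r_{ij}+R)^{-3/2}
+(\bar r_{ij}+R)^{-3/2}\Big]\le C,\\
\frac1N\sum_j(\bar r_{ij}+R)^{-2}\le C\log N .
\end{gathered}
\end{equation}
The fluctuation of a kernel $k$ at particle $i$ is
\[
\Gamma_i[k]=\frac1N\sum_{j\ne i}k(z_i,z_j)-\int k(z_i,z')f(z')\,dz' .
\]
For $k\in\{k_0,\dots,k_3\}$, Lemma \ref{typical} (ii) yields
\begin{equation}\label{split}
\Gamma_i[k]=\frac1N\sum_{j\ne i}(k-k^R)(z_i,z_j)
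+\frac1N\sum_{j\ne i}\big[k^R(z_i,z_j)-k^R(z_i,\bar z_j)\big]
+O(M\delta(0)).
\end{equation}
Here we used $|k^R|/N\le2MR$ and $\int|k-k^R|f\le CMR$. For the same
reason, \eqref{split} remains true if one more label is omitted from all
the sums, including the one in $\Gamma_i$.

We shall use the following elementary fact. If $|q(x)|\le(|x|+R)^{-s}$ and
$|\nabla q(x)|\le(|x|+R)^{-s-1}$ with $s>0$, then
\begin{equation}\label{secant}
|q(x)-q(y)|\le C|x-y|\big[(|x|+R)^{-s-1}+(|y|+R)^{-s-1}\big].
\end{equation}
When $2|x-y|\le\min(|x|,|y|)+R$ this is the mean value theorem. Otherwise
one bounds the two terms separately.

\begin{proof}[Proof of Proposition \ref{velocities}]
We first show that \eqref{count} and \eqref{S3} imply $\sD\ge-1/2$. For
$0<s\le1$ let $D_s=e^{s\Delta}D$. Since $|D|\le C(G+C)$ and
$e^{s\Delta}G\le G+\lambda s$, we have $|D_s(x)|\le C\log(2/|x|)$ uniformly
in $s$. The block matrix $(D_s(x_i-x_j))_{i,j}$, diagonal included, is
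nonnegative. Schur's test and \eqref{count} give, for any $r>0$,
\[
\sD\ge-\frac{|D_s(0)|}N-\sup_{|x|\ge r}|D-D_s|-Cr-CL\delta_*^2 .
\]
We choose first $r$ small, then $s$ small, then $N$ large. This proves
$\sD\ge-1/2$. In particular $Z(0)\in\Omega$. Before $T_*$ the solution
stays in a compact subset of $\Omega$, so it extends beyond $T_*$.

Next we bound $\beta_i=\Gamma_i[k_0]$ by means of \eqref{split}. The first
sum is at most $CL\delta_*^2$. The particles that are not ordinary
contribute at most $CN^{13a-1}\log N$ to the second. For ordinary $j$,
\eqref{secant} with $s=1/2$ bounds the summand by
\[
C\omega\delta(t)\big[(r_{ij}+R)^{-3/2}+(\bar r_{ij}+R)^{-3/2}\big].
\]
Thus $|\beta_i|\le C\omega\delta(t)$ by \eqref{sums}.

Regard $\alpha,\beta,u$ as vectors in $\R^{2N}$. By definition
$\alpha=\beta+\sD u$. The matrix $\nabla\hat v$ is symmetric and lies
between $0$ and $I$. Hence $u_i=-S_i\alpha_i$ with $0\le S_i\le I$, and
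\[
\|u\|_2^2\le-u\cdot\alpha=-u\cdot\beta-u\cdot\sD u
\le\|u\|_2\|\beta\|_2+\tfrac12\|u\|_2^2 .
\]
So $\|u\|_2\le2\|\beta\|_2$. By the Schwarz inequality and \eqref{sums},
\[
|u_i|\le|\alpha_i|\le|\beta_i|+CN^{-1/2}\|u\|_2\le C\omega\delta(t).
\qedhere
\]
\end{proof}

\begin{proof}[Proof of Proposition \ref{occupation}]
Consider a pair that is not tight. If both particles are ordinary, their
errors in position, momentum and velocity are
$O(\omega\delta(T))=o(d_0)$. Otherwise the pair is fast, and the errors are
$O(\delta_*)=o(d_1)$. In both cases they are $o(d_{ij})$. Lemma
\ref{passage} therefore applies, and on $[0,T_*]$
\begin{equation}\label{pairgeom}
cd_{ij}\le|z_i(t)-z_j(t)|\le Cd_{ij},\qquad
O_{ij}(r,[0,T])\le Cr/d_{ij}.
\end{equation}
Summation over dyadic $r\ge e^{-L}$ gives \eqref{onepair}.

Let $J=[s,s+\tau]$ be a window with $\tau\in\{\tau_1,\tau_2\}$ and
$s\le T_*$. We predict the motion in $J$ by
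$\zeta_i(t)=\varphi_{t,s}z_i(s)$, whose position we call $\xi_i(t)$. Both
$\zeta_i$ and $z_i$ are within $C\delta_*$ of $\bar z_i$. Their velocities
thus differ by at most $C\delta_*$, and
\begin{equation}\label{predict}
|x_i(t)-\xi_i(t)|\le C\tau\delta_*,\qquad t\in J\cap[0,T_*].
\end{equation}
For $z,z'\in\cK_s$, in the notation of Lemma \ref{passage}, put
\[
n_r(z,z')=\frac{\one(|z-z'|\ge d_1)}{|z-z'|}\,
\one\Big(\min_{t\in J}|\xi(t)-\xi'(t)|\le r\Big).
\]
By \eqref{pairgeom} and \eqref{predict}, every fast pair satisfies
\begin{equation}\label{Otest}
O_{ij}(r,J)\le Cr\,n_{r+C\tau\delta_*}(z_i(s),z_j(s)).
\end{equation}

Clearly $n_r\le1/d_1$. We claim that
$\int n_r(z,z')\nu_s(z')\,dz'\le Cr(r+\tau)$. Since speeds are at most one,
$n_r\ne0$ implies $|\xi-\xi'|\le3r$ at one of at most $1+\tau/r$ fixed
times. At each such time we change variables by the flow. The resulting
integral is bounded by
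\[
C\int_{|x-x'|\le3r,\ |p'|\le P_1}\frac{dx'dp'}{|p-p'|}\le Cr^2,
\]
which proves the claim.

Under $\nu_s^{\otimes N}$ we now apply Bernstein's inequality conditionally
on $z_i$, and Lemma \ref{ustat} with $y=2W_*$. Outside a set of measure
$O(e^{-2W_*})$ they give
\begin{align*}
\frac1N\sum_{j\ne i}n_r(z_i,z_j)&\le Cr(r+\tau)+\frac{CW_*}{Nd_1},\\
\frac1{N^2}\sum_{i\ne j}n_r(z_i,z_j)&\le Cr(r+\tau)+\frac{CW_*^2}{N^2d_1}.
\end{align*}
By \eqref{transfer}, with high probability $Z(s)$ satisfies these bounds
for all $i$, all windows with $s\le T_*$, and all dyadic $r\in[N^{-2},1]$.
We insert them into \eqref{Otest} and note that
\[
\tau_1\delta_*+\frac{W_*}{Nd_1\tau_1}\le N^{-0.54},\qquad
\tau_2\delta_*+\frac{W_*^2}{N^2d_1\tau_2}\le N^{-1.04}.
\]
This proves \eqref{occ1} for $r\le\tau_1$ and \eqref{occ2} for
$r\le\tau_2$. For $r>\tau_1$, \eqref{occ1} follows from \eqref{count}. For
$r>\tau_2$, \eqref{occ2} follows from \eqref{occ1}.
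\end{proof}

\section{Convergence of the trajectories}\label{sec:traj}

We prove the part of Proposition \ref{stability} that concerns \eqref{S1}.
The argument is deterministic once \eqref{occ1} holds. Let $\sum_j'$ denote
the sum over $j\ne i$ in which the tight partner of $i$, if there is one,
is omitted. Let $\Gamma_i'$ be the corresponding fluctuation, and set
\[
e_i=-\frac1N{\sum_j}'\nabla\Phi(x_i-x_j;v_i,v_j)-F(z_i).
\]
We use two lemmas, which are proved below.

\begin{lemma}\label{force}
For all $i$, all $t\le T_*$ and $k\in\{k_1,k_2,k_3\}$,
\[
\int_0^t\big(M^{-1}|\Gamma_i'[k]|+|e_i|\big)\,ds
\le C(\log N)^{1/3}\delta(t),\qquad
\int_0^t\frac1N{\sum_j}'\frac{ds}{r_{ij}}\le C .
\]
\end{lemma}

\begin{lemma}\label{tight}
If $(i,j)$ is tight, then $|z_i-\bar z_i|\le Cd_0$ on $[0,T_*]$, and
\begin{equation}\label{virial}
\int_0^{T_*}\frac{dt}{Nr_{ij}}\le C\delta_* .
\end{equation}
\end{lemma}

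An ordinary particle satisfies $\dot z_i=\Xi(z_i)+(u_i,e_i)$. The field
$\Xi$ is Lipschitz and $\int_0^t\delta\le\delta(t)/\Lambda$. Proposition
\ref{velocities} and Lemma \ref{force} therefore give
\begin{align*}
|x_i-\bar x_i|&\le C\omega\Lambda^{-1}\delta(t)=o(\delta(t)),\\
|p_i-\bar p_i|&\le C\big(\omega\Lambda^{-1}+(\log N)^{1/3}\big)\delta(t)
=o(\omega\delta(t)).
\end{align*}
Since $d_0=o(\delta_*)$, Lemma \ref{tight} covers the other particles. Thus
\eqref{S1} is strict.

For the next section we note what these lemmas give after summation over
the particles. Using also \eqref{onepair} and Lemma \ref{typical} (iii), we
have
\begin{gather}
\sum_i\int_0^{T_*}\big(|\dot z_i-\Xi(z_i)|+|\Gamma_i[k_2]|
+|\Gamma_i[k_3]|\big)\,dt\prec N^{1/2},\label{total}\\
\frac1N\sum_{i\ne j}\int_0^{T_*}\frac{dt}{r_{ij}}\le CN,\qquad
\frac1N\sum_{\rm slow}\int_0^{T_*}\frac{dt}{r_{ij}}
\le CLN^{-0.04}+CN^{13a}\delta_*\le1 .\label{slow}
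\end{gather}

\begin{proof}[Proof of Lemma \ref{force}]
The sum $\sum_j'$ contains at most two slow pairs, and neither is tight.
By \eqref{onepair},
\begin{equation}\label{slowone}
\frac1N{\sum_{j\ {\rm slow}}}'\int_0^{T_*}\frac{ds}{r_{ij}}
\le\frac{CL}{Nd_0}\le R .
\end{equation}
For the fast pairs we sum \eqref{occ1} over dyadic $r$ between $e^{-L}$ and
$R$. Altogether,
\begin{equation}\label{near}
\frac1N{\sum_j}'\int_0^{T_*}\frac{\one(r_{ij}\le R)}{r_{ij}}\,ds
\le C(R+LN^{-0.54})\le CR .
\end{equation}
With \eqref{sums} this proves the second assertion. It also bounds the time
integral of the first sum in \eqref{split} by $CMR$.

We turn to the second sum in \eqref{split}. If $j$ is not ordinary, then
$(i,j)$ is fast. Since $\bar r_{ij}+R\ge Rr_{ij}/\delta_*$, the summand is
at most $CM\delta_*/(Rr_{ij})$. By \eqref{onepair}, all such $j$ together
contribute at most $CMN^{17a}L/(Nd_1)\le MR$ to the time integral.

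If $j$ is ordinary, \eqref{kernel} and \eqref{secant} with $s=1$ bound the
summand by
\begin{equation}\label{lip}
CM\delta(s)\Big[\frac1{(r_{ij}+R)^2}+\frac1{(\bar r_{ij}+R)^2}
+\frac\omega{\bar r_{ij}+R}\Big].
\end{equation}
By \eqref{sums}, the last two terms contribute at most
$CM\delta(t)\Lambda^{-1}\log N$. In the first term the slow pairs
contribute at most $CM\delta(t)$, by \eqref{slowone} and
$(r+R)^{-2}\le1/(Rr)$. For the fast pairs and a $\tau_1$-window $J$,
summation of \eqref{occ1} over dyadic $r\ge R$ gives
\[
\int_{J\cap[0,T_*]}\frac1N\sum_{j\ {\rm fast}}\frac{ds}{(r_{ij}+R)^2}
\le C\tau_1\log N .
\]
Since $\Lambda\tau_1\le1$, the weighted sum over the windows that meet
$[0,t]$ is a geometric series. It is again at most
$CM\delta(t)\Lambda^{-1}\log N$. This proves the bound for $\Gamma_i'[k]$.

Finally,
\[
|e_i|\le|\Gamma_i'[k_1]|+C\max_j|u_j|\,\frac1N{\sum_j}'\frac1{r_{ij}} .
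\]
By \eqref{sums} and \eqref{near}, the integral of the last term is at most
$C\omega\delta(t)(\Lambda^{-1}+R)$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{tight}]
Put $x=x_i-x_j$, $r=|x|$, $q=p_i-p_j$ and $e=|e_i|+|e_j|$. By \eqref{S1},
$r+|q|\le C\delta_*$, so we may regard $x$ as a vector in $\R^2$. Lemma
\ref{force} gives $\int_0^{T_*}e\prec N^{-1/2}$. The functions
\[
V_0(t)=V(t,\bar z_i(t)),\qquad S_0(t)=\nabla_pV(t,\bar z_i(t))
\]
are Lipschitz, and $S_0$ is symmetric with $cI\le S_0\le I$.

We first derive the equations of the relative motion. In $A_i-A_j$, the
particles within distance $C\delta_*$ of $x_i$ contribute $O(\eta)$, where
$\eta=L\delta_*^2$, by \eqref{count}. The others contribute $O(r)$ by
\eqref{sums}. Let $K=-N^{-1}\nabla\Phi(x;v_i,v_j)$ be the force of $j$ on
$i$. The force of $i$ on $j$ is $-K$. Hence
\begin{equation}\label{relative}
\dot x=S_0q+O(r+\eta),\qquad\dot q=2K+O(r+|q|+e).
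\end{equation}

For the virial inequality, put $\tilde x=S_0^{-1/2}x$ and
$\tilde q=S_0^{1/2}q$. Let $\Pi$ be the projection orthogonal to
$\tilde x$. Then
\[
\frac d{dt}\frac{\tilde x\cdot\tilde q}{|\tilde x|}
=\frac{2x\cdot K}{|\tilde x|}
+\frac{\Pi\tilde q\cdot\big(\Pi\tilde q+O(r+\eta)\big)}{|\tilde x|}
+O(\delta_*+e).
\]
By \eqref{repulsive} the first term is at least $c/(Nr)$. Completing the
square, the second is at least $-C(r+\eta^2/r)$. We have
$\eta^2=o(N^{-1})$, and the differentiated quantity is $O(\delta_*)$.
Integration gives \eqref{virial}.

Next consider the energy of the relative motion,
\[
\mathcal H=\tfrac12\,q\cdot S_0q+\frac2N\Phi(x;V_0,V_0).
\]
Since $v_i,v_j=V_0+O(\delta_*)$, we have
$K=-N^{-1}\nabla\Phi(x;V_0,V_0)+O(\delta_*/(Nr))$. By \eqref{relative} the
leading singular terms in $\dot{\mathcal H}$ cancel, and
\[
|\dot{\mathcal H}|\le C\Big(\frac\eta{Nr}+r^2+|q|^2+\frac LN+\delta_*e\Big).
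\]
The potential term in $\mathcal H$ is $O(L/N)$. Each of $L/N$,
$\eta\delta_*$ and $\delta_*\int e$ is at most $d_0^2$. Using
\eqref{virial} and the first equation of \eqref{relative}, we obtain
\[
r(t)^2+|q(t)|^2\le Cd_0^2+C\int_0^t(r^2+|q|^2)\,ds .
\]
Gronwall's lemma gives $r+|q|\le Cd_0$.

The force $K$ cancels in the equation for $p_i+p_j$, and
$p_i=(p_i+p_j+q)/2$. Therefore
\[
|z_i(t)-\bar z_i(t)|\le Cd_0+C\int_0^t|z_i-\bar z_i|\,ds .
\]
A second use of Gronwall's lemma finishes the proof.
\end{proof}

\section{The bound on the density}\label{sec:density}

We complete the proof of Proposition \ref{stability} by showing that, with
high probability,
\begin{equation}\label{Wgoal}
\sup_{t\le T_*}|W(t)-W(0)|\prec N^{0.95a}.
\end{equation}
Since $W(0)=0$, this makes \eqref{S2} strict.

A source at $x'$ with velocity $v'$ changes the one-particle Hamiltonian,
to first order, by
\[
\sigma(z;x',v')=\Phi(x-x';V(z),v').
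\]
Taking brackets in $z$, define
\[
b(z,z')=\{\theta,\sigma(\cdot\,;x',V(z'))\}(z),\qquad
b_r(z,z')=\{\theta,\chi_r\,\sigma(\cdot\,;x',V(z'))\}(z).
\]
For any kernel $k$ let $U[k]=\sum_i\Gamma_i[k]$. The next lemma, proved at
the end of the section, removes the implicit velocities from $\dot W$.

\begin{lemma}\label{linear}
On the event \eqref{occ1} we have
$\int_0^{T_*}|\dot W+U[b]|\,dt\prec1$.
\end{lemma}

Put $\ell=N^{-a/20}$ and $r_0=N^{-1.07}$, and decompose
\[
b=b_\ell+(b-b_{r_0})+h,\qquad h=b_{r_0}-b_\ell .
\]
The cutoffs are placed inside the bracket so that \eqref{cancel} applies to
each of the three terms.

\medskip
\noindent{\it The long range term.} Let $\mu=N^{-1}\sum_i\delta_{z_i}$. The
kernel $b_\ell$ vanishes on the diagonal, so \eqref{cancel} gives
\[
U[b_\ell]=N\iint b_\ell\;d(\mu-f)^{\otimes2}.
\]
All the measures are supported in a fixed compact set, and
$\|b_\ell\|_{C^8}\prec\ell^{-9}$. Hence
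$U[b_\ell]\prec N\ell^{-9}\|\mu-f\|_{H^{-4}}^2$. In four dimensions
$H^4\subset C^1$, so
\[
\|\mu-\bar\mu\|_{H^{-4}}\le\frac CN\sum_i|z_i-\bar z_i|\prec N^{-1/2}.
\]
Lemma \ref{typical} (iv) now yields
\begin{equation}\label{long}
\int_0^{T_*}|U[b_\ell]|\,dt\prec\ell^{-9}N^{a/4}=N^{0.7a}.
\end{equation}

\medskip
\noindent{\it The short range term.} We have
$b-b_{r_0}\prec\one(|x-x'|\le r_0)/|x-x'|$. The integrals against $f$
contribute $\prec Nr_0\le1$, and the slow pairs are covered by
\eqref{slow}. For the fast pairs we sum \eqref{occ2} over dyadic $r$
between $e^{-L}$ and $r_0$. Thus
\begin{equation}\label{short}
\int_0^{T_*}|U[b-b_{r_0}]|\,dt
\prec1+N\big(N^{0.06}r_0+LN^{-1.04}\big)\prec1 .
\end{equation}

\medskip
\noindent{\it The intermediate term.} The kernel $h$ is supported in
$|x-x'|\le\ell$, and
\begin{equation}\label{hbounds}
|h|+|\nabla_{p,p'}h|\prec\frac1{|x-x'|+r_0},\qquad
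\nabla_{x,x'}h\prec\frac1{(|x-x'|+r_0)^2}.
\end{equation}
Its mean $\bar h(z)=\int h(z,z')f(z')\,dz'$ satisfies $\bar h\prec\ell$ and
$\nabla\bar h\prec1$. The kernel itself is too large for Lemma \ref{ustat}
to be useful, but its time integral is not. Let $s$ be the left endpoint of
a $\tau_2$-window and let $t$ lie in that window. On $\cK_s\times\cK_s$
define
\[
h_{s,t}(z,z')=\int_s^t\Big[\one(|z-z'|\ge d_1)\,
h(t',\varphi_{t',s}z,\varphi_{t',s}z')
-\bar h(t',\varphi_{t',s}z)\Big]dt' .
\]
We check the hypotheses of Lemma \ref{ustat} for the law $\nu_s$, which the
flow maps to $\nu_{t'}$. Lemma \ref{passage} and \eqref{hbounds} give
$m_\infty\prec1/d_1$. Integrating \eqref{hbounds} gives
$m_1\prec\tau_2\ell$. Since $\int(|x|+r_0)^{-2}dx\prec1$, Minkowski's
inequality gives $m_2\prec\tau_2$.

For $m_0$, first omit the indicator. Then the integral over $z$ vanishes by
\eqref{cancel}. The integral over $z'$ is $\prec\tau_2/N$, because
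$|\nu_{t'}-f_{t'}|\le C/N$. Restoring the indicator changes either integral
by
\[
\prec\tau_2\int_{|z|\le Cd_1}\frac{dz}{|x|}\le C\tau_2d_1^3\le\tau_2/N .
\]
So $m_0\prec\tau_2/N$.

We apply Lemma \ref{ustat} with $y=2W_*$, and then \eqref{transfer}. With
high probability,
\begin{equation}\label{mid}
\frac1N\sum_{i\ne j}h_{s,t}(z_i(s),z_j(s))
\prec\tau_2\big(1+W_*^{1/2}+\ell W_*\big)+\frac{W_*^2}{Nd_1}
\prec\tau_2\ell W_* .
\end{equation}
This holds simultaneously for all windows with $s\le T_*$ and all $t$ such
that $t-s$ equals $\tau_2$ or is a multiple of $N^{-3}$. It extends to
every $t$ in the window, since the derivative of the left side in $t$ is
$\prec N/r_0$.

It remains to compare the left side of \eqref{mid} with
$\int_s^tU[h]\,dt'$ for $t\le T_*$. We estimate the errors after summation
over the windows. The term $\bar h$ occurs $N-1$ times instead of $N$
times, which costs $\prec1$. The pairs removed by the indicator are slow,
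by \eqref{pairgeom}. Their contribution to $\int U[h]$ is $\prec1$ by
\eqref{slow}.

In the remaining terms we replace $z_i(t')$ by
$\zeta_i(t')=\varphi_{t',s}z_i(s)$. By \eqref{predict} the positions change
by at most $C\tau_2\delta_*=o(r_0)$. By Gronwall's lemma,
$|z_i-\zeta_i|\le C\Theta_i(J)$ in the window $J$, where
\[
\Theta_i(J)=\int_{J\cap[0,T_*]}|\dot z_i-\Xi(z_i)|\,dt,\qquad
\sum_{i,J}\Theta_i(J)\prec N^{1/2}
\]
by \eqref{total}. Also
$N^{-1}\sum_j(r_{ij}+r_0)^{-1}\le C\delta_*^2/r_0$ by \eqref{count}. It
follows from \eqref{hbounds} that the total replacement error, including
that of $\bar h$, is
\[
\prec\frac{\tau_2\delta_*}N\sum_{i\ne j}\int_0^{T_*}
\frac{dt}{(r_{ij}+r_0)^2}+\tau_2N^{1/2}\,\frac{\delta_*^2}{r_0}.
\]
The second term equals $N^{-0.03+8a}$. In the first, the slow pairs
contribute at most $C$, by \eqref{slow} and $\tau_2\delta_*\le r_0$. By
\eqref{occ2}, the fast pairs contribute at most
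\[
C\tau_2\delta_*N\big(N^{0.06}\log N+N^{-1.04}/r_0\big)\le1 .
\]
Summing \eqref{mid} over the windows, we conclude that
$\int_0^tU[h]\prec\ell W_*=N^{0.95a}$ for all $t\le T_*$. Together with
\eqref{long}, \eqref{short} and Lemma \ref{linear}, this proves
\eqref{Wgoal} and hence Proposition \ref{stability}. \qed

\begin{proof}[Proof of Lemma \ref{linear}]
Put $S(z)=\nabla\hat v(p-A(x))$. Taylor's formula gives
\[
\dot x_i-V(z_i)=u_i=-S(z_i)\alpha_i+O(|\alpha_i|^2).
\]
The potential $\Phi$ is affine in each velocity. Hence
\[
\dot p_i=-\frac1N\sum_{j\ne i}\nabla\Phi(x_i-x_j;V(z_i),v_j)
+\nabla A(x_i)\cdot u_i
+O\Big(|u_i||\Gamma_i[k_2]|
+\frac1N\sum_{j\ne i}\frac{|u_i||u_j|}{r_{ij}}\Big).
\]
On the other hand, the Hamiltonian vector field
$X_\sigma=(\nabla_p\sigma,-\nabla_x\sigma)$ of $\sigma(\cdot\,;x',v')$ is
\[
X_\sigma(z;x',v')=\Big(-SD(x-x')v',\
-\nabla\Phi(x-x';V(z),v')-\nabla A\cdot SD(x-x')v'\Big).
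\]
Recall that $\alpha_i=N^{-1}\sum_{j\ne i}D(x_i-x_j)v_j-A(x_i)$. Comparing
the three formulas, we obtain
\[
\dot z_i-\Xi(z_i)=\frac1N\sum_{j\ne i}X_\sigma(z_i;x_j,v_j)
-\int X_\sigma(z_i;x',V(z'))f(z')\,dz'+\mathcal R_i ,
\]
where, by Proposition \ref{velocities},
\[
\mathcal R_i\prec N^{-1/2}|\Gamma_i[k_2]|
+\frac1N\Big(1+\frac1N\sum_{j\ne i}\frac1{r_{ij}}\Big).
\]
Since $\theta$ is transported by $\Xi$, we have
$-\dot W=\sum_i\nabla\theta(z_i)\cdot(\dot z_i-\Xi(z_i))$. We insert the
previous formula and write $v_j=V(z_j)+u_j$. The kernel $k_3$ has mean
zero, so
\[
-\dot W=U[b]+\sum_ju_j\cdot\Gamma_j[k_3]
+\sum_i\nabla\theta(z_i)\cdot\mathcal R_i .
\]
By \eqref{total} and \eqref{slow}, the absolute values of the last two sums
have time integrals $\prec1$.
\end{proof}

\section{Removing the lower bound on the distances}\label{sec:remove}

\begin{proof}[Proof of Lemma \ref{collision}]
Suppose that $r_{ij}(T_*)=e^{-L}$ for some pair. Speeds are at most one and
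$r_{ij}(0)\ge N^{-2}$. Hence $T_*\ge e^{-L}$, and $r_{ij}\le3e^{-L}$ on
$[T_*-e^{-L},T_*]$. By Fubini's theorem and \eqref{transfer}, this event
has probability at most
\[
e^L\sum_{i<j}\int_0^T\PP\big(\cE,\ t\le T_*,\ r_{ij}(t)\le3e^{-L}\big)\,dt
\le CN^2e^{W_*-L}.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Remark 1]
If $v_i(0)=V(0,\bar z_i(0))$, then $p_i(0)=\bar p_i(0)+\bar\beta_i$. Here
$\bar\beta_i$ is $\Gamma_i[k_0]$ evaluated at
$\bar Z(0)=(\bar z_1(0),\dots,\bar z_N(0))$. By \eqref{split}, in which the
second sum now vanishes, $|\bar\beta_i|\le C\delta(0)$ on $\cE$. This
initial error is $o(\omega\delta(0))$, so the conclusions of Section
\ref{sec:traj} are unchanged. Two further points have to be checked.

First, $W(0)$ no longer vanishes. By Taylor's formula it equals
$-\sum_i\nabla_p\theta_0(\bar z_i(0))\cdot\bar\beta_i$, up to an error
$\prec1$. This sum is $U[k]$ evaluated at $\bar Z(0)$, for the kernel
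$k(z,z')=\nabla_p\theta_0(z)\cdot k_0(z,z')$. The kernel has mean zero in
$z$, and $U$ centers it in $z'$. Distinct pairs are therefore orthogonal,
and the second moment of $U[k]$ is $\prec1$. So we may add the condition
$|W(0)|\le N^{a/2}$ to $\cE$, and \eqref{Wgoal} still makes \eqref{S2}
strict.

Second, the proof of \eqref{transfer} now involves the map
$\bar Z(0)\mapsto Z(0)$. It is injective on $\Omega$. Its Jacobian is
$\det(I+S^{1/2}\sD S^{1/2})$, where $S$ has the diagonal blocks
$S(\bar z_i(0))$. On $\cE$ the matrix $S^{1/2}\sD S^{1/2}$ has trace zero
and is at least $-1/2$. Its Hilbert--Schmidt norm is bounded, by
\eqref{sums}. Since $\log(1+x)\ge x-x^2$ for $x\ge-1/2$, the Jacobian is
bounded below by a positive constant. Thus \eqref{transfer} remains valid.
\end{proof}

\section{Appendix on the Vlasov--Darwin system}

We prove the facts about \eqref{VD} that were used above. The argument
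follows that of Ukai and Okabe \cite{UO} for the two dimensional
Vlasov--Poisson equation.

\begin{proposition}
For every probability density $f_0\in C_c^\infty(\T\times\R^2)$, the system
\eqref{VD} has a unique global solution with the following properties. On
each bounded time interval the support of $f$ is bounded, and so are all
derivatives of $f,\phi,A$ in $(x,p)$. Moreover, $\phi$ and $A$ are locally
Lipschitz in time with values in $C^1(\T)$.
\end{proposition}

\begin{proof}
Let $f\ge0$ be bounded with bounded support, and let $\rho=\int f\,dp$.
Since $|\hat v|\le1$, the continuous map
$A\mapsto D*\int\hat v(p-A)f\,dp$ sends $C(\T)$ into a bounded subset of
$C^1(\T)$. By Schauder's fixed point theorem it has a fixed point $A[f]$.

For two densities $f,\tilde f$, the difference $w=A[f]-A[\tilde f]$
satisfies
\[
w+D*(\Sigma w)=D*q,\qquad0\le\Sigma(x)\le\rho(x)I,\qquad
|q|\le\int|f-\tilde f|\,dp,
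\]
with $\Sigma$ symmetric. Multiplying by $\Sigma w$ and using the positivity
of $D$, we get $\|\Sigma^{1/2}w\|_2\le C\|q\|_\infty$. Since $D\in L^2$,
the equation then gives $\|w\|_\infty\le C\|q\|_\infty$. Since
$\nabla D\in L^1$, it follows that
\begin{equation}\label{Alip}
\|A[f]-A[\tilde f]\|_{C^1}\le C\|f-\tilde f\|_\infty .
\end{equation}
The constant depends only on the bounds for $f,\tilde f$ and their
supports. In particular $A[f]$ is unique. The same estimate holds for
$\phi$.

Let $f^0_t=f_0$. Given $f^n$, let $\Xi^n$ be the Hamiltonian vector field
built from its potentials, and let $f^{n+1}$ be the transport of $f_0$ by
$\Xi^n$. The iterates have mass one and the same supremum. If $P_n(t)$ is
the radius of the momentum support of $f^n_t$, then
\[
\|\nabla\phi^n\|_\infty+\|\nabla A^n\|_\infty
\le C\sup_x\int\frac{\rho^n(y)}{|x-y|}\,dy
\le C\|\rho^n\|_\infty^{1/2}\le CP_n .
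\]
Hence $P_{n+1}(t)\le P+C\int_0^tP_n$, and so $P_n(t)\le Pe^{Ct}$.

On a bounded time interval the charge and current densities are thus
bounded uniformly in $n$. The fields $\Xi^n$ are then uniformly
log-Lipschitz. Their flows, and hence the $f^n$, are uniformly bounded in
$C^\gamma$ for some $0<\gamma<1$. Schauder estimates bound $\phi^n,A^n$ in
$C^{2,\gamma}$, and this bounds $f^{n+1}$ in $C^{1,\gamma}$. Repeating the
step bounds all derivatives uniformly in $n$.

By \eqref{Alip} and the transport equation,
\[
\|f_t^{n+1}-f_t^n\|_\infty\le C\int_0^t\|f_s^n-f_s^{n-1}\|_\infty\,ds .
\]
The iteration therefore converges to a solution, and the same estimate
gives uniqueness. Finally, $\partial_tf$ is bounded, so \eqref{Alip} gives
the Lipschitz continuity in time.
\end{proof}

\begin{thebibliography}{GLZ}
\small
\bibitem[BK]{BK} S. Bauer, M. Kunze, The Darwin approximation of the
relativistic Vlasov--Maxwell system. Ann. Henri Poincar\'e 6 (2005),
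283--308.

\bibitem[BH]{BH} W. Braun, K. Hepp, The Vlasov dynamics and its
fluctuations in the $1/N$ limit of interacting classical particles. Commun.
Math. Phys. 56 (1977), 101--113.

\bibitem[Da]{Da} C. G. Darwin, The dynamical motions of charged particles.
Phil. Mag. 39 (1920), 537--551.

\bibitem[Do]{Do} R. L. Dobrushin, Vlasov equations. Funct. Anal. Appl. 13
(1979), 115--123.

\bibitem[DJ]{DJ} M. Duerinckx, P.-E. Jabin, A duality method for mean-field
limits with singular interactions: The 2D Vlasov--Poisson equation and
fluctuations. arXiv:2608.04104.

\bibitem[FP]{FP} M. Feistl-Held, P. Pickl, On the mean-field limit for the
Vlasov--Poisson system in two dimensions. arXiv:2509.17821.

\bibitem[GLZ]{GLZ} E. Gin\'e, R. Lata{\l}a, J. Zinn, Exponential and moment
inequalities for $U$-statistics. In: High Dimensional Probability II,
Birkh\"auser, 2000, 13--38.

\bibitem[GN]{GN} E. Gin\'e, R. Nickl, Mathematical Foundations of
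Infinite-Dimensional Statistical Models. Cambridge University Press, 2016.

\bibitem[Go]{Go} F. Golse, The mean-field limit for a regularized
Vlasov--Maxwell dynamics. Commun. Math. Phys. 310 (2012), 789--816.

\bibitem[Gr]{Gr} P. Grass, Microscopic derivation of Vlasov equations with
singular potentials. arXiv:2105.06509.

\bibitem[HJ]{HJ} M. Hauray, P.-E. Jabin, Particle approximation of Vlasov
equations with singular forces: propagation of chaos. Ann. Sci. \'Ec. Norm.
Sup\'er. 48 (2015), 891--940.

\bibitem[HL1]{HL1} Z. He, Z. Lin, The mean-field limit for the
three-dimensional Coulomb system with independent initial data.
arXiv:2612.42283.

\bibitem[HL2]{HL2} Z. He, Z. Lin, The Newtonian mean-field limit with
independent initial data. arXiv:2612.43694.

\bibitem[JW]{JW} P.-E. Jabin, Z. Wang, Mean field limit and propagation of
chaos for Vlasov systems with bounded forces. J. Funct. Anal. 271 (2016),
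3588--3627.

\bibitem[KS]{KS} M. Kunze, H. Spohn, Slow motion of charges interacting
through the Maxwell field. Commun. Math. Phys. 212 (2000), 437--467.

\bibitem[La]{La} D. Lazarovici, A particle approximation for the
relativistic Vlasov--Maxwell dynamics. arXiv:1602.07251.

\bibitem[LP]{LP} D. Lazarovici, P. Pickl, A mean field limit for the
Vlasov--Poisson system. Arch. Ration. Mech. Anal. 225 (2017), 1201--1231.

\bibitem[NL]{NL} C. W. Nielson, H. R. Lewis, Particle-code models in the
nonradiative limit. Methods Comput. Phys. 16 (1976), 367--388.

\bibitem[Pa]{Pa} C. Pallard, The initial value problem for the relativistic
Vlasov--Darwin system. Int. Math. Res. Not. (2006), Art. ID 57191.

\bibitem[SAI]{SAI} R. Sospedra-Alfonso, M. Agueh, R. Illner, Global
classical solutions of the relativistic Vlasov--Darwin system with small
Cauchy data: the generalized variables approach. Arch. Ration. Mech. Anal.
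205 (2012), 827--869.

\bibitem[UO]{UO} S. Ukai, T. Okabe, On classical solutions in the large in
time of two-dimensional Vlasov's equation. Osaka J. Math. 15 (1978),
245--261.

\bibitem[Y]{Y} H.-T. Yau, Relative entropy and hydrodynamics of
Ginzburg--Landau models. Lett. Math. Phys. 22 (1991), 63--80.
\end{thebibliography}

\end{document}
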